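\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\cH{\mathcal H}
\def\cV{\mathcal V}
\def\cP{\mathcal P}
\def\cE{\mathcal E}
\def\cT{\mathcal T}
\def\one{\mathbf 1}
\def\pd{\partial}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A Northcott Theorem for Variations of Mixed Hodge Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider admissible variations of mixed Hodge structure with prescribed graded quotients on the finite covers of a complex curve. We show that the degree and Kato's height bound the genus of the field of definition. If the extension data have no isotrivial or abelian part, only finitely many variations have bounded degree and height. This is the function field form of Kato's finiteness conjecture with fixed graded quotients, and it gives the Northcott property for transcendental Abel--Jacobi classes. The proof rests on a bound for the zeros of a normal function which is uniform over all covers.
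\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a smooth connected complex algebraic curve with completion $\bar S$ and function field $K$. Let $\cH$ be a polarized integral variation of Hodge structure of weight $-k<0$ on $S$, with unipotent local monodromy. A \emph{normal function} is a holomorphic horizontal section of the family of intermediate Jacobians
$$
   J(\cH)=\cH/(F^0+\cH_{\ZZ}).
$$
Equivalently, it is an extension of $\ZZ(0)$ by $\cH$ in the category of variations of mixed Hodge structure. Families of algebraic cycles give normal functions which are admissible \cite{SZ,Sa2}.

A cycle on a variety over $K$ is usually defined only over a finite extension of $K$. Its normal function then lives on a \emph{cover} of $S$, by which we mean a finite, possibly ramified, morphism $f:T\to S$ from a smooth connected curve. It has a height $h(\nu)\geq0$. For $k=1$ this is the self-intersection number of the cohomology class of $\nu$, as in \cite{Be}, and it is proportional to the total curvature of Hain's biextension metric \cite{H}. For $k\geq 2$ it measures the residues of $\nu$.

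More generally, fix finitely many pure variations $\cH_w$ of weight $w$ on $S$, with unipotent local monodromy. Fix also an integral polarization of each
$$
   \cP_{w,k}=\Hom(\cH_w,\cH_{w-k}),\qquad k\geq1 .
$$
A \emph{framed variation} on a cover $T$ is an admissible integral variation of mixed Hodge structure $\cV$ on a Zariski open subset of $T$, together with isomorphisms $\Gr^W_w\cV\cong f^*\cH_w$. Its \emph{singular points} are the points of $T$ around which it has non-trivial monodromy. It extends across all other points of $T$. Kato \cite{K2} attaches to $\cV$ a height
$$
   h(\cV)=\sum_w\sum_{k\geq1}h_{w,k}(\cV),
$$
which we recall in \S\ref{ss:kato}. We omit his terms with $k=0$, which depend only on the $\cH_w$ and on $\deg f$.

The quotient $\hat h(\cV)=h(\cV)/\deg f$ is unchanged by pullback to a further cover. Passing to the limit over all covers, we obtain a height on the set of isomorphism classes of framed variations over $\bar K$. A framed variation has no non-trivial automorphisms, so each class has a smallest field of definition $K(\cV)$.

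Kato conjectured that there are only finitely many semistable mixed motives of given type and bounded height over a number field \cite{K1,K2}. He points out the basic obstacle in \cite{K1}: there is in general no moduli space to which Northcott's theorem could be applied. The same obstacle is present over $K$, since $J(\cH)$ is usually not algebraic. Our main result is that Northcott's theorem nevertheless holds over $K$, in bounded degree, once the graded quotients are fixed.

\begin{dfn}
The variation $\cH$ \emph{has no isotrivial part} if no non-zero rational vector has a finite monodromy orbit. It \emph{has no abelian part} if its very general fiber has no non-zero rational Hodge substructure of type $\{(-1,0),(0,-1)\}$. The second condition is empty unless $k=1$.
\end{dfn}

\begin{thm}\label{thm:main}
Suppose that no $\cP_{w,k}$ has an isotrivial or an abelian part. Then, for all $d$ and $B$, there are only finitely many isomorphism classes of framed variations $\cV$ over $\bar K$ such that
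$$
   [K(\cV):K]\leq d,\qquad \hat h(\cV)\leq B .
$$
\end{thm}

\begin{rem}
For normal functions both hypotheses are necessary. An isotrivial part gives uncountably many constant normal functions, of height zero, on a fixed cover. An abelian part gives an abelian scheme. Its complete intersection curves of a given degree define uncountably many normal functions, whose heights are rational. Compare \cite{Ga} for the failure of Northcott's theorem on algebraic varieties over function fields.
\end{rem}

The field $K$ has covers of a given degree $d\geq 2$ with arbitrarily many branch points. The main difficulty is therefore to bound the ramification, and this requires no hypothesis on the $\cH_w$. The following is the analog of Mahler's inequality \cite{M} between the discriminant and the height of an algebraic number.

\begin{thm}\label{thm:disc}
There is a constant $c$, depending only on the $\cH_w$ and the polarizations, with the following property. Let $\cV$ be a framed variation on a cover $T$ of degree $d$ with function field $K(\cV)$. Then $\cV$ has at most $h(\cV)$ singular points, and
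$$
   g(\bar T)\leq c\,d\,\bigl(h(\cV)+d\bigr).
$$
\end{thm}

At a branch point two determinations of $\cV$ come together, so their difference vanishes. This leads to the following theorem, which was conjectured by Green and Griffiths.

\begin{thm}[\cite{BP1,BP2,KNU,Sch}]\label{thm:zl}
The zero locus of an admissible normal function on a smooth complex algebraic variety is algebraic.
\end{thm}

On a curve, this says that each non-zero admissible normal function has finitely many zeros. We need a bound which does not involve the genus of the cover or the position of its branch points. This is the key technical result of the paper.

\begin{thm}\label{thm:zeros}
There is a constant $c=c(\cH)$ with the following property. Let $T\to S$ be a cover of degree $d$, and let $\nu$ be a non-zero admissible normal function on a Zariski open subset of $T$. Then the number of zeros of $\nu$, counted with multiplicity, is at most
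$$
   c\,\bigl(h(\nu)+d\bigr).
$$
\end{thm}

For an abelian scheme this follows from a projective embedding and the comparison of the canonical height with a Weil height. In general we construct a function on $J(\cH)$ with a logarithmic pole along the zero section, whose Laplacian is bounded below along horizontal curves. Over a compact part of $S$ it suffices to cut off the logarithm of the Hodge norm inside an embedded ball, in the spirit of Lazarsfeld's estimate for Seshadri constants \cite{L}. Near a puncture the lattice collapses, and the cost of the cutoff grows like a power of $|\log|s||$. We recover this loss from horizontality. In most of the collapsing directions a horizontal curve is transverse to the short vectors, and we use the classical fact that $\log|u|$ is subharmonic on a minimal surface. The remaining directions occur only for $k=1$ and behave like a Tate curve. The construction occupies \S\S\ref{s:pot}--\ref{s:zeros}.

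For $k\geq2$, the link with the height is provided by the function which Hayama and Pearlstein \cite{HP} use to twist the mixed Hodge metric. For a normal function, the version of it built from Deligne's $\delta$-splitting is $1+\sum_j\|\delta_j\|^{2/k}$, where $\delta_j$ is the component of $\delta$ of type $(-j,j-k)$. Up to bounded factors and the constant term, this is also Kato's archimedean height \cite{K2}. With suitable weights it becomes subharmonic.

\begin{thm}\label{thm:tau}
Let $k\geq2$. For every normal function on a Riemann surface, the function
$$
   \tau=\Bigl(\,\sum_{j=1}^{k-1}\binom{k-2}{j-1}\|\delta_j\|^2\Bigr)^{1/k}
$$
is subharmonic.
\end{thm}

In \S\ref{s:fin} we deduce Theorem \ref{thm:disc} from Theorem \ref{thm:zeros}. The covers then lie in a bounded family, and we obtain Theorem \ref{thm:main} from the algebraicity of loci of Hodge classes \cite{CDK,BPS} and a rigidity argument.

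\begin{rem}
The graded quotients are fixed throughout. We do not prove the function field form of Kato's conjecture for pure variations \cite{K1}, in which the $\cH_w$ themselves vary, and we make no claim over number fields.
\end{rem}

\section*{Applications}

\subsection*{Algebraic Cycles}
Let $X$ be a smooth projective variety over $K$. After shrinking $S$ and passing to a finite cover, $H^{2p-m-1}(X)(p)$ defines a variation of weight $-m-1$ with unipotent local monodromy. Let $\cH_{\rm tr}$ be its torsion-free quotient by the isotrivial and abelian parts. A homologically trivial class $Z\in CH^p(X_{\bar K},m)$ has an Abel--Jacobi class $AJ_{\rm tr}(Z)$, which is an admissible normal function over $\bar K$ with values in $J(\cH_{\rm tr})$. By semisimplicity, Theorem \ref{thm:main} applies to $\cH_{\rm tr}$.

\begin{cor}
As $Z$ ranges over the homologically trivial classes defined over extensions of $K$ of degree at most $d$, only finitely many of the classes $AJ_{\rm tr}(Z)$ have height at most $B$.
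\end{cor}

For example, let $X$ be the mirror quintic family, with $p=2$ and $m=0$. Then $\cH_{\rm tr}$ is all of $H^3$, and $h$ is Beilinson's geometric height up to sign. Theorem \ref{thm:disc} bounds the size of the branch locus of the normal function, which is called the open string discriminant in \cite{JW}.

\subsection*{Analytic Curves}
For $k=1$ the height is the integral of a flat $2$-form on $J(\cH)$, the Betti form (cf.\ \cite{GZ}). Our zero estimate does not use admissibility, and it yields an analog of Chow's theorem.

\begin{thm}\label{thm:chow}
Let $k=1$, and let $Z\subset J(\cH)$ be a closed irreducible horizontal analytic curve which is not contained in a fiber. Then $Z$ has finite Betti area if and only if it is the image of an admissible normal function on an algebraic cover of $S$.
\end{thm}

\section*{Notations and conventions}
\begin{itemize}
\item Lattices are torsion free. We write $\cH^j=\cH^{j,-k-j}$. The polarization is $Q$, and the Hodge metric is $\langle\ ,\ \rangle$, with norm $\|\cdot\|$. The quotient norm on $\cH/F^0$ is $\|\cdot\|_F$.
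\item The flat connection is $D+\theta+\bar\theta$. Here $D$ is unitary and preserves each $\cH^j$, the Higgs field $\theta$ lowers $j$ by one, and $\bar\theta$ is both the conjugate and the adjoint of $\theta$. In a local coordinate $z=x+iy$ we write $\theta$ for $\theta(\pd/\pd z)$. We have $D_{\bar z}\theta=0$.
\item Subscripts $x,y,z,\bar z$ on sections denote flat derivatives. We put $\Delta=\pd_x^2+\pd_y^2$ and $|du|^2=|u_x|^2+|u_y|^2$. The measure $\Delta u\,dx\,dy$ does not depend on the coordinate.
\item We fix a smooth function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$.
\item The letters $c$ and $C$ denote positive constants. In \S\S\ref{s:pot}--\ref{s:zeros} they depend only on $\cH$ and on choices already made, and never on the normal function or the cover.
\end{itemize}

\section{Heights}

\subsection{Normal Functions}
Every element of $\cH/F^0$ has a unique representative
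$$
   v=\xi+i\delta,\qquad \xi\in\cH_{\RR},\qquad
   \delta=\sum_{j=1}^{k-1}\delta_j\in\cH_{\RR},\qquad \delta_j\in\cH^{-j}.
$$
It satisfies $\|\delta\|\leq\|v\|_F\leq\|v\|\leq\sqrt2\,\|v\|_F$. A point of $J(\cH)$ determines $\delta$, which is Deligne's $\delta$-splitting up to sign, and it determines $\xi$ modulo $\cH_{\ZZ}$. We call $v$ a \emph{lift} of the point. For $k=1$ we have $\delta=0$.

\begin{lem}\label{lem:eqs}
Let $v$ be a smooth local lift of a normal function, and put $\beta=v_z$ and $\alpha=v_{\bar z}$. Then $\beta\in\cH^{-1}$, $\alpha\in\cH^0$ and
$$
   v_{z\bar z}=\bar\theta\beta+\theta\alpha,\qquad D_{\bar z}\beta=\theta\alpha .
$$
If $k=1$, then $\alpha=\bar\beta$. If $k\geq2$, then
$$
   \alpha=2i\,\bar\theta\delta_1,\qquad D_z\delta_1=\beta/2i,\qquad
   D_z\delta_j=-\theta\delta_{j-1}\quad(2\leq j\leq k-1).
$$
\end{lem}
\begin{proof}
The section $v$ differs from a holomorphic representative by a smooth section of $F^0$. Hence $\alpha\in F^0$, and $\beta\in F^{-1}$ by horizontality. Moreover,
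$$
   \beta-\bar\alpha=2i\,\delta_z=2i\,(D_z\delta+\theta\delta),\qquad
   \bar\alpha\in\textstyle\bigoplus_{j\leq-k}\cH^j .
$$
Comparing Hodge types gives the types of $\alpha$ and $\beta$ and the last two assertions. The first display follows by comparing types in $\beta_{\bar z}=\alpha_z$.
\end{proof}

We attach to a normal function $\nu$ the measure
\begin{equation}\label{eq:omega}
   \omega_\nu=\one_{\{\|\delta\|\leq1\}}\,\|\beta\|^2\,dx\,dy .
\end{equation}
For $k=1$, the Betti form $Q(d\xi\wedge d\xi)$ equals $4\omega_\nu$.

\subsection{Degenerations}\label{ss:deg}
Let $s=e^{2\pi iz}$ be a coordinate at a puncture. Let $H$ be the reference fiber, $N$ the monodromy logarithm, and $W$ the monodromy weight filtration centered at $-k$. We use the following results of \cite{S} and \cite[(2.20), (3.12)]{CKS}.
\begin{itemize}
\item[(a)] The period map is $F(z)=e^{zN}e^{\Gamma(s)}.F_\infty$, where $\Gamma$ is holomorphic and $\Gamma(0)=0$. The pair $(F_\infty,W)$ is a mixed Hodge structure polarized by $N$.
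\item[(b)] There is a real operator $\delta_\infty$, which commutes with $N$ and lowers $W$ by two, such that $(\hat F,W)=(e^{-i\delta_\infty}.F_\infty,W)$ is split over $\RR$. Let $\hat I^{a,b}$ be its bigrading, and let $Y$ act on $\hat I^{a,b}$ by $a+b+k$. Then $Y$ is a real infinitesimal isometry of $Q$, and $[Y,N]=-2N$.
\item[(c)] The map $\zeta\mapsto e^{\zeta N}.\hat F$ is a polarized variation on the upper half-plane. It is an $SL_2$-orbit.
\end{itemize}
Let $F_*$, $H_*^j$, $|\cdot|$ and $\theta_*$ be the Hodge filtration, decomposition, norm and Higgs field of (c) at $\zeta=i$. Put
$$
   g=g(z)=e^{xN}y^{-Y/2}.
$$

\begin{lem}\label{lem:approx}
The operator $g^{-1}$ carries the Hodge decomposition, the Hodge norm and the operator $y\theta$ at $z$ to within $O(1/y)$ of $\bigoplus H^j_*$, $|\cdot|$ and $\theta_*$.
\end{lem}
\begin{proof}
Since $y^{Y/2}$ fixes $\hat F$, for $|\zeta-i|\leq\frac12$ we have
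$$
   g^{-1}.F(x+y\zeta)=e^{\zeta N}\bigl(\Ad(y^{Y/2})(e^{\Gamma}e^{i\delta_\infty})\bigr).\hat F
   =e^{\zeta N}\bigl(1+O(1/y)\bigr).\hat F .
$$
The error term is holomorphic in $\zeta$, so its derivative at $\zeta=i$ is also $O(1/y)$.
\end{proof}

In particular $\|\theta\|\leq C/y$, and $\|\lambda\|=O(y^{(j+k)/2})$ for a fixed $\lambda\in W_j$ and bounded $x$. Since $g^{-1}$ acts on $\Gr^W_j$ by $y^{(j+k)/2}$, we also have
\begin{equation}\label{eq:lattice}
   |g^{-1}\lambda \bmod W_{j-1}|\geq c\,y^{(j+k)/2}\qquad
   \text{for }\lambda\in H_{\ZZ}\cap W_j,\quad\lambda\notin W_{j-1}.
\end{equation}

\subsection{Kato's Height}\label{ss:kato}
Let $\nu$ be an admissible normal function on a Zariski open subset $T^\circ$ of a cover $T$, and let $p\in\bar T-T^\circ$. We use the notation of \S\ref{ss:deg} for $f^*\cH$ at $p$. The Lefschetz decomposition writes $\Gr^W_{-2}H$ as the direct sum of $N\Gr^W_0H$ and a primitive part, which is zero if $k=1$. For $k\geq2$, the formula
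$$
   |n|_p^2=|Q(n,N^{k-2}n)|
$$
defines a Euclidean norm on the real primitive classes of type $(-1,-1)$.

Now consider the limit mixed Hodge structure of the extension defined by $\nu$, with its Deligne bigrading $I^{a,b}$. By the Lefschetz decomposition we can lift $1\in\ZZ(0)$ to
\begin{equation}\label{eq:e}
   e\in I^{0,0},\qquad\text{with }\im e\in W_{-2}H
   \text{ and with $n=Ne\in I^{-1,-1}$ primitive}.
\end{equation}
The class of $n$ in $\Gr^W_{-2}H$ is real. It is the \emph{residue} $\res_p\nu$. The height of $\nu$ is
$$
   h(\nu)=\int_{T^\circ}Q(d\xi\wedge d\xi)\quad(k=1),\qquad\qquad
   h(\nu)=\sum_p|\res_p\nu|_p^{2/k}\quad(k\geq2).
$$

Let $\cV$ be a framed variation, and put $\cV_{w,k}=W_w\cV/W_{w-k-1}\cV$. Then $h_{w,1}(\cV)$ is the height of the normal function with values in $J(\cP_{w,1})$ defined by $\cV_{w,1}$.

For $k\geq2$ we follow \cite[\S\S1--2]{K2}. At $p$, grade the relative weight filtration by means of the Deligne bigrading. By a theorem of Deligne, there is a unique compatible grading of the weight filtration of $\cV$ for which $N$ has no component of degree $-1$ and has primitive components of degree $\leq-2$. These components define real primitive classes $N_{p,w,k}$ of type $(-1,-1)$ in the limit of $\cP_{w,k}$, and
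$$
   h_{w,k}(\cV)=\sum_p|N_{p,w,k}|_p^{2/k}.
$$
This number depends only on $\cV_{w,k}$. For a normal function it is the height defined above.

\begin{lem}\label{lem:sing}
A framed variation $\cV$ has at most $h(\cV)$ singular points.
\end{lem}
\begin{proof}
At a singular point $p\in T$, the operator $N\neq0$ acts trivially on the graded quotients. The relative weight filtration is therefore the weight filtration of $\cV$. Since $N$ is a $(-1,-1)$-morphism of the limit, some $N_{p,w,2}$ is non-zero. This class is induced by $e^N-1$, so it is integral, and $|N_{p,w,2}|_p\geq1$.
\end{proof}

\begin{lem}\label{lem:diff}
Let $\cV$ and $\cV'$ be framed variations on $T$. Suppose that there are framed isomorphisms $\cV_{w,k-1}\cong\cV'_{w,k-1}$ and $\cV_{w-1,k-1}\cong\cV'_{w-1,k-1}$. Then there is an admissible normal function $\nu$ with values in $J(\cP_{w,k})$, defined wherever both variations are non-singular, such that:
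\begin{itemize}
\item[(a)] $\nu(p)=0$ if and only if the framed fibers of $\cV_{w,k}$ and $\cV'_{w,k}$ at $p$ are isomorphic;
\item[(b)] $\cV_{w,k}$ and $\nu$ determine $\cV'_{w,k}$ up to isomorphism;
\item[(c)] $h(\nu)\leq2h_{w,k}(\cV)+2h_{w,k}(\cV')$.
\end{itemize}
\end{lem}
\begin{proof}
Framed isomorphisms are unique, so the two given ones agree on their common subquotient. Let $\cE\subset\Hom(\cV_{w,k},\cV'_{w,k})$ consist of the filtered maps which induce one and the same scalar multiple of both. It is an admissible subvariation, and an extension of $\ZZ(0)$ by $f^*\cP_{w,k}$. Let $\nu$ be its class.

A splitting of $\cE$ is a framed isomorphism, which gives (a). Composition of maps shows that $\nu$ is additive for a triple $\cV,\cV',\cV''$, which gives (b).

If $k=1$, then $\nu$ is the difference of the two extension classes, and (c) holds because $h$ is a semipositive quadratic form. If $k\geq2$, choose $e$ as in \eqref{eq:e} for $\cE$. It is a filtered and bigraded isomorphism between the limits, and it satisfies $N'e-eN=n$. Since $n$ is primitive, $e$ carries Deligne's grading for $N$ to Deligne's grading for $N'$. Hence $\res_p\nu=N'_{p,w,k}-N_{p,w,k}$, and (c) follows from the triangle inequality.
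\end{proof}

\subsection{The Twisting Function}

\begin{proof}[Proof of Theorem \ref{thm:tau}]
Put $w_j=\binom{k-2}{j-1}$, so that $w_0=w_k=0$, and let $u=\tau^k=\sum w_j\|\delta_j\|^2$. Write $a_j=D_z\delta_j$ and $a_j'=D_{\bar z}\delta_j=\bar a_{k-j}$. By Lemma \ref{lem:eqs},
$$
   a'_j=-\bar\theta\delta_{j+1}\quad(1\leq j\leq k-2),\qquad\qquad
   D_{\bar z}a_j=\theta\bar\theta\delta_j\quad(1\leq j\leq k-1).
$$
Conjugation gives $D_za_j'=\bar\theta\theta\delta_j$. Therefore
$$
   \pd_z\pd_{\bar z}\|\delta_j\|^2=\|a_j\|^2+\|a_j'\|^2+\|\bar\theta\delta_j\|^2+\|\theta\delta_j\|^2 .
$$
Here $\theta\delta_j=-a_{j+1}$ for $j\leq k-2$, and $\bar\theta\delta_j=-a'_{j-1}$ for $j\geq2$. Summing over $j$, we obtain
\begin{equation}\label{eq:boch}
   u_{z\bar z}\geq\sum_j\,(w_{j-1}+w_j)\|a_j\|^2+(w_j+w_{j+1})\|a'_j\|^2
   \geq\tfrac14\|\beta\|^2 .
\end{equation}
On the other hand, $|u_z|\leq\sum w_j(\|a_j\|+\|a_j'\|)\|\delta_j\|$, and
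$$
   \frac{w_j}{w_{j-1}+w_j}+\frac{w_j}{w_j+w_{j+1}}
   =\frac{k-j}{k-1}+\frac{j}{k-1}=\frac{k}{k-1}.
$$
By the Cauchy--Schwarz inequality, $|u_z|^2\leq\frac k{k-1}\,u\,u_{z\bar z}$. Consequently, for $\epsilon>0$,
\begin{equation}\label{eq:tau}
   \pd_z\pd_{\bar z}(\epsilon+u)^{1/k}\geq\frac{\epsilon}{k}\,(\epsilon+u)^{\frac1k-2}\,u_{z\bar z}\geq0 .
\end{equation}
The theorem follows on letting $\epsilon$ decrease to zero.
\end{proof}

\begin{lem}\label{lem:mass}
If $\nu$ is admissible, then $h(\nu)$ is finite and $\int_{T^\circ}\omega_\nu\leq C_k\,h(\nu)$, where $C_k$ depends only on $k$.
\end{lem}
\begin{proof}
Work near $p\in\bar T-T^\circ$, with $0\leq x\leq1$ and with $e$ as in \eqref{eq:e}. The period map of the extension has a local normal form as in \S\ref{ss:deg}(a); see \cite[\S3]{HP}. So $\sigma=e^{zN}e^{\Gamma(s)}e$ is a lift of $1$ to $F^0$. Up to sign, $\nu$ is the class of $e_{\ZZ}-\sigma$, where $e_{\ZZ}$ is an integral lift of $1$. Hence $v'=v-(e_{\ZZ}-\re e)$ is congruent to $\re e-\sigma$ modulo $F^0$. It follows that
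$$
   \|v'\|\leq\sqrt2\,\Bigl\|\sum_{j\geq1}\frac{z^j}{j!}N^{j-1}n\Bigr\|+O(y^{k/2-1}).
$$

Suppose that $k\geq2$, and let $\hat n\in\hat I^{-1,-1}$ represent $\res_p\nu$. By Lemma \ref{lem:approx}, the quantity $y^{-k/2}\|z^jN^{j-1}n\|$ tends to $|N^{j-1}\hat n|$. If $\hat n\neq0$, it generates a copy of the $(k-2)$-th symmetric power of the standard $SL_2$-orbit. So this limit is $|\res_p\nu|_p$ times a constant depending only on $j$ and $k$. Thus $\rho=(1+\tau^k)^{1/k}$ satisfies
$$
   \limsup_{y\to\infty}\,\rho/y\leq C_k\,|\res_p\nu|_p^{2/k}.
$$
The mean of $\rho$ over $0\leq x\leq1$ is a convex function of $y$. By Stokes' theorem, the total mass of $\Delta\rho$ is the sum over $p$ of the limiting slopes of these means, which is at most $C_kh(\nu)$. By \eqref{eq:boch} and \eqref{eq:tau}, $\Delta\rho\,dx\,dy\geq c_k\,\omega_\nu$. This proves the lemma for $k\geq2$.

For $k=1$ only the finiteness needs proof. In this case $n=0$, so $v'$ is a real, single-valued and bounded section near $p$. By Lemma \ref{lem:eqs}, $D_zv'=\beta-\theta v'$ and $D_{\bar z}D_zv'=\theta\bar\theta v'$. Hence
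$$
   \pd_z\pd_{\bar z}\|v'\|^2=2\|\beta-\theta v'\|^2+2\|\theta v'\|^2\geq\|\beta\|^2 .
$$
A bounded subharmonic function has finite Riesz mass near a puncture.
\end{proof}

Thus, for $k=1$, the form $d\xi$ is a square integrable representative of the cohomology class of $\nu$. By \cite{Z}, $h(\nu)$ is the value of the polarization on this class in $H^1(\bar T,j_*f^*\cH_{\QQ})$, where $j:T^\circ\to\bar T$ is the inclusion.

\section{Potentials near a puncture}\label{s:pot}
We work over the neighborhood $y>y_0$ of a puncture of $S$, with the notation of \S\ref{ss:deg}. We enlarge $y_0$ whenever necessary. If $\Psi$ is a function on $J(\cH)$, then $d\Psi$ and $\Delta\Psi$ refer to its composition with an arbitrary local normal function. Inequalities for $\Delta\Psi$ are meant in the sense of distributions, away from the zeros of that normal function.

\begin{thm}\label{thm:local}
Over $y>y_0$ there is a continuous function $\Phi:J(\cH)\to[-\infty,0]$ such that:
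\begin{itemize}
\item[(a)] $\Phi$ is finite off the zero section, and $\Phi-\log\|v\|_F^2$ is bounded near each point of the zero section, where $v$ is the small lift;
\item[(b)] $\Delta\Phi\geq-C\,\one_{\{\|\delta\|\leq1\}}\|\beta\|^2-C\,y^{-3/2}$.
\end{itemize}
\end{thm}

The error term in (b) is integrable in $y$. We prove the theorem for $k\geq2$ in this section, and for $k=1$ in the next.

\subsection{Two Logarithms}

\begin{lem}\label{lem:pole}
Let $r$ and $\vartheta$ be positive functions of a local coordinate, with $r$ smooth. Suppose that $\|\theta\|\leq\vartheta$, $|d\log r|\leq\vartheta$ and $|\Delta\log r|\leq\vartheta^2$. Put $q=\|v\|_F^2/r^2$. Then
$$
   \Delta\bigl(\chi(q)\log q\bigr)\geq-C\,\one_{\{q\leq1\}}\,r^{-2}\|\beta\|^2-C\vartheta^2 .
$$
\end{lem}
\begin{proof}
The class of $v$ is a holomorphic section of $\cH/F^0$. The Chern connection of this bundle differs from $D$ by $O(\|\theta\|)$, and its curvature is $O(\|\theta\|^2)$. Hence $\Delta\log q\geq-C\vartheta^2$. Where $\frac12\leq q\leq1$, the same facts give $|dq|^2+|\Delta q|\leq C(r^{-2}\|\beta\|^2+\vartheta^2)$.
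\end{proof}

The second lemma is a perturbed form of the subharmonicity of $\log|u|$ for conformal harmonic maps. Let $u$ be a smooth map from an open subset of $\{y>y_0\}$ to a Euclidean space. Suppose that at each point there are orthogonal vectors $\gamma_1,\gamma_2$ of the same length $\gamma$, and a number $\varepsilon\geq0$, such that
\begin{equation}\label{eq:conf}
   |u_x-\gamma_1|+|u_y-\gamma_2|\leq C\Bigl(\varepsilon+\frac{|u|}y\Bigr),\qquad
   |\Delta u|\leq\frac Cy\Bigl(\gamma+\varepsilon+\frac{|u|}y\Bigr).
\end{equation}
Fix constants $r>0$, $a\geq0$ and $m\geq a+\frac12$. Put
$$
   R^2=|u|^2+r^2y^{-2m},\qquad q=\frac{R^2}{r^2y^{-2a}},\qquad \ell=\frac1{4(m-a)},
$$
and define
$$
   G_{r,a,m}(u)=\chi(q)\,(\log q+q^{\ell}-1).
$$
This function vanishes for $|u|\geq ry^{-a}$, and it lies between $-C\log y$ and $0$.

\begin{lem}\label{lem:conf}
Let $G=G_{r,a,m}(u)$, $X=\gamma/R$ and $X'=\varepsilon/R+1/y$. Then $|dG|\leq C(X+X')$. Where $q\geq\frac12$ we have $|\Delta G|\leq C(X^2+X'^2)$. Where $q\leq\frac12$ we have
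$$
   \Delta G\geq c\,\bigl(\one_{\{|u|\leq ry^{-m}\}}+y^{-1/2}\bigr)X^2-C\,y^{1/2}X'^2 .
$$
\end{lem}
\begin{proof}
Add one coordinate and put $U=r^{-1}y^a\,(u,\,ry^{-m})$, so that $q=|U|^2$. By \eqref{eq:conf},
$$
   \frac{U_x}{|U|}=\frac{(\gamma_1,0)}R+O(X'),\qquad
   \frac{U_y}{|U|}=\frac{(\gamma_2,0)}R+O(X'),\qquad
   \frac{\Delta U}{|U|}=O(XX'+X'^2).
$$
Let $\kappa=r^2y^{-2m}/R^2$. Since $\gamma_1$ and $\gamma_2$ are orthogonal and of equal length, Bessel's inequality gives
$$
   \frac{\Delta q}{q}=4X^2+O(XX'+X'^2),\qquad
   \frac{|dq|^2}{q^2}\leq4(1-\kappa)X^2+O(XX'+X'^2).
$$
This proves the first two assertions. For $q\leq1$ it also gives
$$
   \Delta(\log q+q^\ell)\geq4(\kappa+\ell^2q^\ell)X^2-C(XX'+X'^2).
$$
Now $q^\ell\geq y^{-1/2}$, and $\kappa\geq\frac12$ where $|u|\leq ry^{-m}$. Finally, we bound the term $CXX'$ by $\ell^2y^{-1/2}X^2+C'y^{1/2}X'^2$.
\end{proof}

\subsection{Normalized Lifts}
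Put $\tilde v=g^{-1}v$. It is invariant under the monodromy $(z,v)\mapsto(z+1,e^Nv)$. Define a real linear map $\iota:H_*^{-1}\to F_*^{-1}$ by
$$
   \iota(b)=b+\bar b\quad(k=1),\qquad\qquad \iota(b)=b\quad(k\geq2).
$$
Let $b$ be the component of $g^{-1}\beta$ in $H_*^{-1}$. By Lemmas \ref{lem:eqs} and \ref{lem:approx}, $|b|$ is comparable to $\|\beta\|$, and
\begin{equation}\label{eq:jet}
\begin{gathered}
   |g^{-1}v_x-\iota(b)|+|g^{-1}v_y-\iota(ib)|\leq C\,(|b|+|\im\tilde v|)/y,\\
   |g^{-1}\Delta v|\leq C\,(|b|/y+|\im\tilde v|/y^2).
\end{gathered}
\end{equation}
For $k=1$ we have, more precisely,
\begin{equation}\label{eq:jet2}
   g^{-1}\Delta v=\frac4y\,(\bar\theta_*b+\theta_*\bar b)+O(|b|/y^2).
\end{equation}

Let $\pi$ be the projection modulo a real subspace which is stable under $N$ and $Y$, and let $u=\pi\tilde v$. We have $\pd_xg^{-1}=-y^{-1}Ng^{-1}$ and $\pd_yg^{-1}=(2y)^{-1}Yg^{-1}$. Therefore
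\begin{equation}\label{eq:proj}
\begin{aligned}
   du&=\pi g^{-1}dv+O(|u|/y),\\
   \Delta u&=\pi g^{-1}\Delta v+O\bigl(|\pi g^{-1}dv|/y+|u|/y^2\bigr).
\end{aligned}
\end{equation}

\subsection{The Inner Potential}
Let $\pi_0$ be the projection of the real vector space $H_{\CC}$ modulo $W_{-3,\RR}$. No non-zero real vector of $W_{-3}$ lies in $F_*^{-1}$. Indeed, its leading term would be a non-zero real element of $F^{-1}$ in a pure Hodge structure of weight at most $-3$. Hence $\pi_0\iota$ is injective. We give $H_{\CC}/W_{-3,\RR}$ a Euclidean metric for which $\pi_0\iota$ is an isometric embedding.

Let $\mu$ be the rank of $\cH$. Put $a=\frac12$ if $k=1$, and $a=0$ if $k\geq2$. For a small constant $r_0>0$, let $U_0\subset J(\cH)$ be the set of points which have a lift with
$$
   |\pi_0\tilde v|\leq r_0\,y^{-a}.
$$
By \eqref{eq:lattice}, such a lift is unique modulo $H_{\ZZ}\cap W_{-3}$. Moreover $\|\delta\|\leq1$ on $U_0$. Define $G_0=G_{r_0,a,\mu}(\pi_0\tilde v)$ on $U_0$, and extend it by zero.

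Next let $r'$ be small compared with $r_0$. By \eqref{eq:lattice}, a point has at most one lift with $\|v\|_F\leq r'y^{-\mu}$. For this lift define
$$
   P=\chi(q)\log q,\qquad q=\|v\|_F^2/(r'y^{-\mu})^2,
$$
and extend $P$ by zero. On the support of $P$ we have $|\pi_0\tilde v|\leq r_0y^{-\mu}$.

\begin{lem}\label{lem:inner}
For every sufficiently small $r_0$ there is a constant $c_0\in(0,\frac12]$ such that $\Psi_0=G_0+c_0P$ satisfies
$$
   \Delta\Psi_0\geq-C\,\one_{U_0}\,y^{2a}\|\beta\|^2-C\,y^{-3/2}.
$$
\end{lem}
\begin{proof}
Let $u=\pi_0\tilde v$, and note that $|\im\tilde v|\leq C|u|$. By \eqref{eq:jet} and \eqref{eq:proj}, condition \eqref{eq:conf} holds with
$$
   \gamma_1=\pi_0\iota(b),\qquad\gamma_2=\pi_0\iota(ib),\qquad \gamma=|b|,\qquad\varepsilon=|b|/y .
$$
Thus $X'=(X+1)/y$ and $y^{1/2}X'^2\leq2y^{-3/2}(X^2+1)$. For large $y$, the resulting multiple of $y^{-3/2}X^2$ in Lemma \ref{lem:conf} is absorbed by $cy^{-1/2}X^2$. So
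$$
   \Delta G_0\geq c\,\one_{\{|u|\leq r_0y^{-\mu}\}}\,y^{2\mu}|b|^2
   -C\,\one_{U_0}\,y^{2a}|b|^2-C\,y^{-3/2}.
$$
By Lemma \ref{lem:pole}, $\Delta P\geq-Cy^{2\mu}|b|^2-Cy^{-2}$ on the support of $P$. It remains to take $c_0$ small.
\end{proof}

If $k\geq2$ then $a=0$, and $\Phi=\Psi_0/c_0$ proves Theorem \ref{thm:local}.

\section{Weight $-1$}\label{s:one}
Now let $k=1$, so that $v=\xi$ is real. Lemma \ref{lem:inner} leaves the term $y\|\beta\|^2$ on $U_0$, and we need a function whose Laplacian is at least this large there. In this section $W$ denotes the filtration of $H_{\RR}$.

\subsection{Toric Directions}
Define
$$
   E=H_{\RR}\cap\hat I^{0,0}\cap\ker N^2,\qquad H'=E\oplus NE,\qquad L=W_{-2}+E .
$$
Since $N:\hat I^{0,0}\to\hat I^{-1,-1}$ is bijective, $NE=H_{\RR}\cap\hat I^{-1,-1}\cap\ker N$. By the polarization, $Q$ pairs $E$ perfectly with $NE$. The subspace $L$ is stable under $N$ and $Y$.

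The subspace $H'$ is a real subvariation of the $SL_2$-orbit. For $e\in E_{\CC}$, the vectors $e+\zeta Ne$ and $e+\bar\zeta Ne$ have types $(0,-1)$ and $(-1,0)$ at $\zeta$. The orthogonal complement $H''$ of $H'$ is also a subvariation, so $\theta_*$ preserves both. We write $b=b'+b''$ accordingly.

\begin{lem}\label{lem:toric}
We have $L\cap F_*^{-1}=H'$. Moreover, $Q(\theta_*\bar b,\lambda)=\frac i2\,Q(\bar b,\lambda)$ for all $\lambda\in NE$ and $b\in H_*^{-1}$.
\end{lem}
\begin{proof}
Clearly $H'\subset L\cap F_*^{-1}$. For the converse it suffices to consider a real vector $\lambda\in W_{-2}\cap F_*^{-1}$. It lies in the piece $e^{iN}\hat I^{-1,-1}$ of the Deligne bigrading of $(F_*,W)$. Write $\lambda=e^{iN}\lambda_0$ with $\lambda_0\in\hat I^{-1,-1}$. The components $\lambda_0$ and $iN\lambda_0$ of $\lambda$, of weights $-2$ and $-4$, are both real. So $N\lambda_0=0$ and $\lambda\in NE$.

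For the second assertion we may assume that $b=b'$. Then $\bar b=e+iNe$ with $e\in E_{\CC}$, and $\theta_*\bar b$ is the $(-1,0)$-component of $Ne$. This component is $\frac i2(e-iNe)$. The assertion follows because $Q(Ne,\lambda)=0$.
\end{proof}

\subsection{Betti Coordinates}
Let $\Lambda=W_{-2}\cap\ker N$, and let $\Lambda_0=NE\oplus(\Lambda\cap W_{-3})$. The subspace $\Lambda$ is rational, but $\Lambda_0$ need not be. Consider the linear functions of $\xi$
$$
   t=Q(\xi,\cdot\,)|_{\Lambda_0},\qquad w=Q(\xi,\cdot\,)|_{\Lambda_{\CC}\cap F^0_\infty}.
$$
They are invariant under $e^{xN}$ and under translation by $W_{-2}$. The space $\Lambda_{\CC}$ is spanned by $\Lambda_0$, by $\Lambda_{\CC}\cap F_\infty^0$ and by the conjugate of the latter. Hence $(t,w)$ determines $Q(\xi,\cdot\,)|_\Lambda$, and the values of $(t,w)$ on $H_{\ZZ}$ form a discrete group. We fix Euclidean and hermitian norms on the targets of $t$ and $w$.

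\begin{lem}\label{lem:betti}
Along a normal function,
\begin{gather*}
   c\,y^{-1}|b'|^2-C\,y^{-3}|b|^2\leq|dt|^2\leq C\,y^{-1}|b|^2,\\
   |\Delta t|\leq C\,y^{-3/2}|b|,\qquad\qquad |\Delta(yt)|\leq C\,y^{-1}|b|,\\
   |w_z|\leq C|b|,\qquad\qquad |w_{\bar z}|+|w_{z\bar z}|\leq C\,e^{-6y}|b| .
\end{gather*}
\end{lem}
\begin{proof}
We have $\|\Delta\xi\|\leq C|b|/y$, and $\|\lambda\|=O(y^{-1/2})$ for $\lambda\in\Lambda$. This gives the upper bounds for $dt$, $\Delta t$ and $w_z$. For $\lambda\in\Lambda\cap W_{-3}$ we have $\|\lambda\|=O(1/y)$, which gives the bound for the corresponding components of $\Delta(yt)$.

Let $\lambda\in NE$. Then $g^{-1}\lambda=y^{-1/2}\lambda$, and so
$$
   t(\lambda)_z=y^{-1/2}\bigl(Q(b',\lambda)+O(|b|/y)\bigr).
$$
Writing $b'=e-iNe$, we have $Q(b',\lambda)=Q(e,\lambda)$. This gives the lower bound for $dt$. By \eqref{eq:jet2},
$$
   \bigl(y\,t(\lambda)\bigr)_{z\bar z}
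   =2y^{-1/2}\re\Bigl(Q(\theta_*\bar b,\lambda)+\frac1{2i}Q(\bar b,\lambda)\Bigr)+O(y^{-3/2}|b|).
$$
The first term vanishes by Lemma \ref{lem:toric}.

Finally, let $\lambda\in\Lambda_{\CC}\cap F^0_\infty$. Then $e^{zN}e^{\Gamma(s)}\lambda=\lambda+\sigma(z)$ lies in $F^0(z)$, where $\sigma$ is holomorphic and $\|\sigma\|+\|\sigma_z\|=O(e^{-6y})$. Since $\xi_{\bar z}\in F^0$ and $F^0$ is isotropic, $w(\lambda)_{\bar z}=-Q(\xi_{\bar z},\sigma)$. This identity and its $z$-derivative give the last estimate.
\end{proof}

Choose $r\in(0,\frac14]$ so small that no non-zero value of $(t,w)$ on $H_{\ZZ}$ has $|t|\leq4r$ and $|w|\leq4r$. Let $O\subset J(\cH)$ be the open set of points which have a lift with $|t|<2r$ and $|w|<2r$. Using this lift, we regard $t$ and $w$ as functions on $O$.

\subsection{The Outer Potential}
Let $\pi_1:H_{\RR}\to H_{\RR}/L$ be the projection. By Lemma \ref{lem:toric}, $\pi_1\iota(b)$ depends only on $b''$ and determines it. Give $H_{\RR}/L$ a Euclidean metric for which $|\pi_1\iota(b)|=|b''|$.

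The operator $Y$ is non-negative on $H_{\RR}/L$, and $t$ is injective on $L/W_{-2}$. Therefore
$$
   |e^{-xN}\xi\bmod W_{-2}|\leq C\,(|\pi_1\tilde\xi|+|t|).
$$
Choose $r_1$ small compared with $r$, and let $U_1$ be the set of points which have a lift with $|\pi_1\tilde\xi|\leq r_1$ and $|t|\leq r_1$. By the last inequality, this lift is unique modulo $H_{\ZZ}\cap W_{-2}$, and it satisfies $|t|<r$ and $|w|<r$. Define
$$
   G_1=\chi(|t|^2/r_1^2)\;G_{r_1,0,1/2}(\pi_1\tilde\xi)
$$
on $U_1$, and extend it by zero.

Now choose the constant $r_0$ of Lemma \ref{lem:inner} small compared with $r_1$. Since $|t|\leq Cy^{-1/2}|\pi_0\tilde\xi|$, we obtain
\begin{equation}\label{eq:nest}
   U_0\subset U_1,\qquad\text{and}\qquad
   |\pi_1\tilde\xi|\leq r_1y^{-1/2},\quad|yt|\leq1\quad\text{on }U_0 .
\end{equation}

Let $\phi:[0,\infty)\to[-r,0]$ be smooth and non-decreasing, with $\phi'=1$ on $[0,r/2]$ and $\phi=0$ on $[r,\infty)$. On $O$ define
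$$
   \psi=y\,\phi(\rho/y),\qquad\rho=(1+|yt|^2)^{1/2}.
$$
This function vanishes where $|t|\geq r$.

\begin{lem}\label{lem:outer}
On $O$ we have $\Delta(G_1+\psi)\geq c\,\one_{U_0}\,y|b|^2-C\,(|b|^2+y^{-3/2})$.
\end{lem}
\begin{proof}
Let $u=\pi_1\tilde\xi$. The operators $\theta_*$ and $\bar\theta_*$ preserve $H'_{\CC}$, and $H'\subset L$. So \eqref{eq:jet}, \eqref{eq:jet2} and \eqref{eq:proj} show that \eqref{eq:conf} holds with $\gamma=|b''|$ and $\varepsilon=|b|/y$. Since $R\geq r_1y^{-1/2}$, we have
$$
   X\leq Cy^{1/2}|b|,\qquad X'\leq Cy^{-1/2}|b|+1/y .
$$
Where $q\geq\frac12$ we even have $X\leq C|b|$. By Lemma \ref{lem:conf} and \eqref{eq:nest}, the function $G=G_{r_1,0,1/2}(u)$ satisfies
$$
   \Delta G\geq c\,\one_{U_0}\,y|b''|^2-C(|b|^2+y^{-3/2}).
$$
The cutoff in $t$ equals $1$ near $U_0$. By Lemma \ref{lem:betti}, its derivatives contribute at most
$$
   C\,|dt|\,|dG|+C\,(|dt|^2+|\Delta t|)\log y\leq C\,(|b|^2+y^{-3/2}).
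$$
So $G_1$ satisfies the same inequality as $G$.

Since $y$ is harmonic,
$$
   \Delta\psi=\phi'(\rho/y)\,\Delta\rho+y\,\phi''(\rho/y)\,|d(\rho/y)|^2 .
$$
We have $|d(\rho/y)|\leq|dt|+y^{-2}$, so the second term is $O(|b|^2+y^{-3})$. The Hessian of $\rho$ as a function of $yt$ is at least $\rho^{-3}$, and its gradient has norm at most $1$. Hence
$$
   \Delta\rho\geq\rho^{-3}|d(yt)|^2-|\Delta(yt)|\geq\rho^{-3}|d(yt)|^2-C(|b|^2+y^{-2}).
$$
On $U_0$ we have $\rho\leq2$, $\phi'(\rho/y)=1$ and $|d(yt)|^2\geq\frac12y^2|dt|^2-y^{-2}$. By Lemma \ref{lem:betti}, therefore,
$$
   \Delta\psi\geq c\,\one_{U_0}\,y|b'|^2-C(|b|^2+y^{-2}).
$$
The lemma follows by adding the two estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local} for $k=1$]
By Lemmas \ref{lem:inner} and \ref{lem:outer}, for a small $c_1\in(0,1]$ the function
$$
   \Psi=\psi+G_1+c_1\Psi_0\leq0
$$
satisfies inequality (b) on $O$. It vanishes where $|t|\geq r$. It remains to cut it off in the variable $w$. Put
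$$
   \psi'=\chi(|w|^2/r^2)\log(|w|^2/r^2),\qquad \Phi=(c_0c_1)^{-1}\max(\Psi,\psi'),
$$
where $\psi'=-\infty$ if $w=0$. Then $\Phi$ vanishes where $|t|\geq r$ or $|w|\geq r$, so it extends by zero to $J(\cH)$.

On the support of $P$ we have $|w|\leq C\|\xi\|$. Hence $P\geq\log|w|^2-C$ throughout $O$. Since $c_0c_1\leq\frac12$ and $|w|<1$, it follows that
$$
   \Psi\geq-\tfrac14y-C\log y+\log|w| .
$$
On the other hand, $\psi'\leq2\log|w|+C$. So for large $y$, the inequality $\psi'>\Psi-1$ forces $|w|\geq e^{-y}$. In particular $\max(\Psi,\psi')=\Psi$ near the zero section, which proves (a).

The function $\log|w|^2$ is plurisubharmonic in $w$, and its first and second derivatives are $O(|w|^{-2})$. Where $|w|\geq e^{-y}$, Lemma \ref{lem:betti} therefore gives
$$
   \Delta\psi'\geq-C|b|^2-Ce^{-4y}(|b|^2+|b|)\geq-C(|b|^2+y^{-3/2}).
$$
Thus both $\Psi$ and $\psi'$ satisfy (b) on the open set $\{\psi'>\Psi-1\}$, and hence so does their maximum. On the open set $\{\psi'<\Psi\}$ the maximum is $\Psi$. These two sets cover the complement of the zero section in $O$.
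\end{proof}

\section{Zero estimate}\label{s:zeros}
We first glue the local potentials by taking maxima, a standard device (cf.\ \cite{D}).

\begin{lem}\label{lem:global}
There are a continuous function $\Phi:J(\cH)\to[-\infty,0]$ over $S$ which satisfies Theorem \ref{thm:local}(a), and a continuous area form $\eta\geq0$ of finite mass on $S$, such that
$$
   \Delta(\Phi\circ\nu)\,dx\,dy\geq-C\omega_\nu-\eta
$$
for every local normal function $\nu$ on $S$, away from its zeros.
\end{lem}
\begin{proof}
Let $S_0$ be the compact complement of the neighborhoods $\{y>y_0+3\}$ of the punctures. Choose $r\leq1$ less than half of $\|\lambda\|_F$ for every non-zero lattice vector $\lambda$ over $S_0$. Lemma \ref{lem:pole}, with this constant $r$, gives a function $\Phi_0$ with the required properties over $S_0$.

Let $\Phi_1$ be the function of Theorem \ref{thm:local} at a puncture. By property (a) and compactness, $|\Phi_0-\Phi_1|$ is bounded by some $A>0$ over $y_0+1\leq y\leq y_0+2$. Choose a smooth function $\kappa(y)\in[0,1]$ which equals $0$ near $y_0+1$ and $1$ near $y_0+2$. Over this annulus put
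$$
   \Phi=\max\bigl(\Phi_0-2A\kappa,\ \Phi_1-2A(1-\kappa)\bigr).
$$
It agrees with $\Phi_0$ near the first boundary circle and with $\Phi_1$ near the second. We take $\eta=Cy^{-3/2}dx\,dy$ near the punctures, and $\eta$ sufficiently large on $S_0$.
\end{proof}

\begin{thm}\label{thm:count}
Let $f:T\to S$ be a proper holomorphic map of degree $d\geq1$ from a connected Riemann surface. Let $\nu$ be a non-zero normal function on the complement of a discrete subset of $T$, not assumed to be admissible. Then $\nu$ has at most $C\,(\int\omega_\nu+d)$ zeros, counted with multiplicity.
\end{thm}
\begin{proof}
We may assume that $\int\omega_\nu$ is finite. Let $\varphi=\Phi\circ\nu$. The inequality of Lemma \ref{lem:global} holds off a discrete subset of $T$. Since $\varphi\leq0$, the removable singularity theorem for subharmonic functions shows that $\varphi$ is locally integrable and that the inequality holds on all of $T$. At a zero $p$ of multiplicity $m_p$ we have $\varphi=m_p\log|z|^2+O(1)$. Therefore
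\begin{equation}\label{eq:pl}
   \Delta\varphi\,dx\,dy\geq4\pi\sum_pm_p[p]-C\omega_\nu-f^*\eta .
\end{equation}
If $S$ is compact, it suffices to integrate.

Otherwise, let $\varrho\geq0$ be a smooth function on $S$ which equals $y$ near each puncture. Let $\kappa:[0,\infty)\to[0,1]$ be smooth and convex, with $\kappa(0)=1$ and $\kappa=0$ on $[1,\infty)$. The function $\kappa_M=\kappa(f^*\varrho/M)$ has compact support, and it increases to $1$ as $M\to\infty$. By convexity, $\Delta\kappa_M\geq-CM^{-1}|\Delta f^*\varrho|$. Since $\varphi\leq0$,
$$
   \int_T\varphi\,\Delta\kappa_M\,dx\,dy\leq\frac CM\int_T|\varphi|\,|\Delta f^*\varrho|\,dx\,dy .
$$
The right side tends to zero, because $\Delta f^*\varrho$ has compact support. Testing \eqref{eq:pl} against $\kappa_M$, we obtain
$$
   4\pi\sum_pm_p\leq C\int_T\omega_\nu+d\int_S\eta .\qedhere
$$
\end{proof}

Theorem \ref{thm:zeros} follows from Theorem \ref{thm:count} and Lemma \ref{lem:mass}.

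\section{Finiteness}\label{s:fin}

\subsection{Fields of Definition}\label{ss:disc}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
The first assertion is Lemma \ref{lem:sing}. Let $T'$ be the normalization of the union of the components of $T\times_ST$ other than the diagonal. It has degree $d(d-1)$ over $S$. Let $\cV_1$ and $\cV_2$ be the two pullbacks of $\cV$ to $T'$. The heights of each of them on the components of $T'$ add up to $(d-1)h(\cV)$.

Since $T$ has function field $K(\cV)$, the variations $\cV_1$ and $\cV_2$ are not isomorphic on any component of $T'$. On each component choose $(w,k)$, with $k$ minimal, such that $(\cV_1)_{w,k}\not\cong(\cV_2)_{w,k}$. Lemma \ref{lem:diff} gives a non-zero admissible normal function on that component. By Theorem \ref{thm:zeros}, these normal functions have in total at most
$$
   C\,\bigl(4(d-1)h(\cV)+d(d-1)\bigr)
$$
zeros.

Let $p\in T$ be a non-singular point of $\cV$ with ramification index $e_p$. There are $e_p-1$ points of $T'$ over $(p,p)$. At each of them $\cV_1$ and $\cV_2$ have the same framed fiber, so each of them is a zero. The sum of $e_p-1$ over such points is therefore at most $Cd\,(h(\cV)+d)$. The singular points contribute at most $d\,h(\cV)$ to the ramification of $\bar T\to\bar S$. The points over $\bar S-S$ contribute at most $d\cdot\#(\bar S-S)$. The Riemann--Hurwitz formula completes the proof.
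\end{proof}

\subsection{Normal Functions}\label{ss:nf}
We use three known results. Let $X$ be a smooth connected quasi-projective variety.
\begin{itemize}
\item[(I)] \cite{Sa2,BFNP} An admissible normal function $\nu$ on $X$ has a class $[\nu]\in H^1(X,\cH_{\ZZ})$, which is a Hodge class. Every rational Hodge class in $H^1(X,\cH_{\QQ})$ has a positive multiple of this form. If $[\nu]=0$, then $\nu$ is constant: it comes from the intermediate Jacobian of $H^0(X,\cH)$.
\item[(II)] \cite{Z,Sa1} Consider a family of smooth projective curves over $X$ with disjoint sections removed, and a polarized variation of weight $-k$ on the total space. The groups $H^1$ of the fibers form an admissible variation of mixed Hodge structure on $X$, and the Leray spectral sequence is compatible with mixed Hodge structures. The kernel of the residue maps at the punctures is pure of weight $1-k$.
\item[(III)] \cite{CDK,BPS} Consider an admissible integral variation of mixed Hodge structure on $X$, with a polarization $Q_0$ of $\Gr^W_0$. For each $B$, the pairs $(x,\gamma)$ with $\gamma$ an integral class in $F^0_x\cap W_0$ and $Q_0(\gamma,\gamma)\leq B$ form an algebraic variety which is finite over $X$.
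\end{itemize}

\begin{thm}\label{thm:nf}
Suppose that $\cH$ has no isotrivial or abelian part. Then only finitely many admissible normal functions $\nu$ over $\bar K$ satisfy $[K(\nu):K]\leq d$ and $\hat h(\nu)\leq B$.
\end{thm}
\begin{proof}
Suppose that there are infinitely many. Then there is a sequence $\nu_i$ of them which are pairwise non-conjugate over $K$. Let $T_i$ be the cover with function field $K(\nu_i)$. Mark on $\bar T_i$ the singular points of $\nu_i$ and the points over $\bar S-S$, and let $T_i^\circ$ be the complement of the marked points.

By Theorem \ref{thm:disc}, the genus, the degree and the number of marked points are bounded. The marked covers therefore belong to finitely many algebraic families. After passing to a subsequence, the $T_i^\circ$ are fibers of one family $\cT\to X$ as in (II), and the maps $T_i^\circ\to S$ are induced by a morphism $\cT\to S$. The fundamental group of each fiber has image of finite index in $\pi_1(S)$. Since $\cH$ has no isotrivial part, its pullback has no invariants on any fiber.

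We apply (III) to the variation $\mathcal R$ of (II), taken modulo torsion. If $k=1$, then $W_0\mathcal R$ is the intersection cohomology of the fibers, and $Q_0([\nu_i],[\nu_i])=h(\nu_i)$. If $k\geq2$, the residues embed $\Gr^W_0\mathcal R$, up to a Tate twist, in the sum over the marked points of the primitive parts of $\Gr^W_{-2}H$. For the induced polarization,
$$
   Q_0([\nu_i],[\nu_i])=\sum_p|\res_p\nu_i|_p^2\leq h(\nu_i)^k .
$$
In both cases these numbers are bounded. So infinitely many of the classes $[\nu_i]$ lie on one irreducible component of the variety in (III). Replace $X$ by a resolution of this component. We may then assume that $\mathcal R$ has a global flat Hodge section $\gamma$ whose value at a point $x_i$ is $[\nu_i]$.

Since the fibers have no invariants, the Leray spectral sequence gives an isomorphism of mixed Hodge structures
$$
   H^1(\cT,\cH_{\QQ})\cong H^0(X,\mathcal R_{\QQ}).
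$$
By (I), some multiple $m\gamma$ with $m\geq1$ is the class of an admissible normal function $\nu$ on $\cT$. The torsion subgroup of $H^1(T_i^\circ,\cH_{\ZZ})$ has order independent of $i$. After multiplying $m$ and $\nu$ by this order, (I) shows that
\begin{equation}\label{eq:spread}
   \nu|_{T_i^\circ}=m\,\nu_i\qquad\text{for all }i .
\end{equation}

For $i\neq j$, the images of $\nu_i$ and $\nu_j$ in $J(\cH)$ meet in a countable set. Hence, for a very general $s\in S$, we can choose points $p_i\in T_i^\circ$ over $s$, and the values $\nu_i(p_i)\in J(\cH_s)$ are pairwise distinct. Moreover the fiber $\cT_s$ of $\cT\to S$ is smooth.

On a connected component $Z$ of $\cT_s$ the variation is constant. So the class of $\nu|_Z$ is a morphism of mixed Hodge structures $H_1(Z,\ZZ)\to\cH_s$. Its image can have only the types $(-1,0)$, $(0,-1)$ and $(-1,-1)$. The first two are excluded because $\cH$ has no abelian part. The third is excluded because a Hodge class in a very general fiber has a finite monodromy orbit. So the class vanishes, and $\nu|_Z$ is constant by (I).

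It follows that $\nu(\cT_s)$ is finite. Multiplication by $m$ on $J(\cH_s)$ has finite fibers. By \eqref{eq:spread}, the points $\nu_i(p_i)$ therefore lie in a finite set, which is a contradiction.
\end{proof}

\subsection{Variations of Mixed Hodge Structure}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the framed variations $\cV$ with $[K(\cV):K]\leq d$ and $\hat h(\cV)\leq B$. We show by induction on $k$ that, for every $w$, the subquotients $\cV_{w,k}$ fall into finitely many isomorphism classes over $\bar K$. For $k=0$ there is only one class.

Let $k\geq1$. By induction we may fix the classes of $\cV_{w,k-1}$ and $\cV_{w-1,k-1}$. Fix also one variation $\cV$ with these subquotients. If $\cV'$ is another, Lemma \ref{lem:diff} gives an admissible normal function $\nu$ with values in $J(\cP_{w,k})$. It is defined over the compositum of $K(\cV)$ and $K(\cV')$, which has degree at most $d^2$, and it satisfies $\hat h(\nu)\leq4B$. By Theorem \ref{thm:nf} there are finitely many possibilities for $\nu$, and $\nu$ determines $\cV'_{w,k}$. This completes the induction. For $w$ and $k$ large, $\cV_{w,k}=\cV$.
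\end{proof}

\subsection{Analytic Curves}

\begin{proof}[Proof of Theorem \ref{thm:chow}]
One implication is contained in Lemma \ref{lem:mass}. Conversely, suppose that $Z$ has finite Betti area. Since $J(\cH)\to S$ is proper, the normalization $T$ of $Z$ is proper over $S$, of some finite degree $d$. The map $T\to J(\cH)$ is a generically injective normal function $\nu$.

Form $T'$ as in \S\ref{ss:disc}. On each component of $T'$, the difference of the two pullbacks of $\nu$ is non-zero and has finite Betti area. By Theorem \ref{thm:count} it has finitely many zeros. So $T\to S$ has finitely many ramification points. By the Riemann existence theorem it is an algebraic cover.

It remains to check admissibility at a point of $\bar T-T$. There we have $\xi(z+1)=e^N\xi(z)+\lambda$ with $\lambda\in H_{\ZZ}$. If $\lambda_0\in\ker N$, then $\|\lambda_0\|$ is bounded. Hence, for all large $y$,
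$$
   |Q(\lambda,\lambda_0)|^2=\Bigl|\int_0^1Q(\xi_x,\lambda_0)\,dx\Bigr|^2\leq C\int_0^1\|\beta\|^2\,dx .
$$
The right side is integrable in $y$, so $\lambda$ is orthogonal to $\ker N$. Thus $\lambda=(e^N-1)\lambda'$ for some $\lambda'\in H_{\QQ}$. The extension of rational local systems splits near the puncture, and so the relative weight filtration exists.

The section $\xi'=\xi+\lambda'$ is single-valued. Let $I(y)$ be the $L^2$-norm of $\|\xi'\|$ over $0\leq x\leq1$. Since $\|\theta\|\leq C/y$,
$$
   I'(y)\leq\frac Cy\,I(y)+C\Bigl(\int_0^1\|\beta\|^2\,dx\Bigr)^{1/2}.
$$
Hence $I$ grows at most polynomially in $y$. The Hodge norm is comparable, up to powers of $y$, to a smooth norm on Deligne's canonical extension. So the holomorphic section $\xi'\bmod F^0$ has no Laurent coefficients of negative order in a frame of the canonical extension of $\cH/F^0$. The limit Hodge filtration of the extension therefore exists, and $\nu$ is admissible.
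\end{proof}

\end{document}
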